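\documentclass[12pt]{amsart}
\usepackage{amssymb, enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\MCG}{\mathrm{MCG}}
\newcommand{\Homeo}{\mathrm{Homeo}}

\title[Superrigidity into homeomorphism groups of surfaces]
{Superrigidity from Chevalley groups into area-preserving homeomorphism groups of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every action of a finite index subgroup of $\mathrm{SL}(n,\Z)$, $n\geq 4$, on a compact surface by area-preserving homeomorphisms factors through a finite group. The same holds for elementary Chevalley groups over finitely generated commutative rings, for all irreducible root systems of rank at least $2$ other than $A_2$. This establishes, for these groups, the area-preserving Zimmer conjecture on surfaces with no differentiability assumption. It strengthens the superrigidity of Farb--Kaimanovich--Masur and Mimura for mapping class group targets.
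\end{abstract}

\keywords{Zimmer's conjecture; Surface homeomorphisms; Property (T); Elementary Chevalley groups; Linking numbers}

\maketitle

\section{Main result}

By the \textit{Farb--Kaimanovich--Masur theorem} \cite{KM}, \cite{FM}, a higher rank lattice has only finite images in the mapping class group $\MCG(\Sigma)$ of a closed oriented surface. Mimura \cite{Mim} extended this to finite index subgroups of elementary Chevalley groups over finitely generated commutative rings. Thus, when such a group acts on $\Sigma$, a finite index subgroup acts by maps \textit{isotopic} to the identity.

\textit{Zimmer's conjecture} \cite{Zim87} predicts more: if the action preserves area, then a finite index subgroup should act \textit{trivially}. For diffeomorphisms, this was proved for non-uniform lattices such as finite index subgroups of $\mathrm{SL}(n,\Z)$ by Polterovich \cite{Pol} and Franks--Handel \cite{FH03}, \cite{FH06}. Brown--Fisher--Hurtado \cite{BFH} and Brown--Damjanovi\'c--Zhang \cite{BDZ} went on to higher dimensions. All of these works need at least one derivative. In this paper, we treat homeomorphisms.

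\begin{theorem}[Main Theorem]\label{thm:main}
Let $\Phi$ be a reduced irreducible root system of rank at least $2$, different from $A_2$. Let $\Sigma$ be a compact connected surface, possibly non-orientable or with boundary.
\begin{enumerate}[$(i)$]
\item Let a finite index subgroup $\Gamma$ of $\E(\Phi,\Z)$ act on $\Sigma$ by homeomorphisms. Then some finite index subgroup of $\Gamma$ fixes every point in the support of every $\Gamma$-invariant probability measure.
\item Let $A$ be a finitely generated unital commutative ring, and let $\Gamma$ have finite index in $\E(\Phi,A)$. Let $\mu$ be a probability measure on $\Sigma$ of full support, for instance the normalized area. Then every homomorphism from $\Gamma$ into the group $\Homeo(\Sigma,\mu)$ of $\mu$-preserving homeomorphisms has finite image.
\end{enumerate}
\end{theorem}

Here $\E(\Phi,A)$ is the simply connected elementary Chevalley group, generated by the root unipotents $x_\alpha(a)$ with $\alpha\in\Phi$ and $a\in A$. The theorem covers all finite index subgroups of $\mathrm{SL}(n,\Z)$ for $n\geq 4$, of $\mathrm{Sp}(2n,\Z)$ for $n\geq 2$, and of the universal lattices $\mathrm{SL}(n,\Z[t_1,\dots,t_k])$ for $n\geq 4$.

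One step of the proof applies to Kazhdan groups in general. Recall that a measure-preserving action on $(X,\mu)$ has \textit{discrete spectrum} if $L^2(X,\mu)$ is a sum of finite dimensional subrepresentations. It is \textit{profinite} if the vectors with finite orbit are dense in $L^2(X,\mu)$.

\begin{theorem}\label{thm:spectrum}
Let $\Gamma$ be a group with property $(\mathrm{T})$ acting on a closed oriented surface $\Sigma$ by orientation-preserving homeomorphisms. Assume that its image in $\MCG(\Sigma)$ is finite, which is automatic for the sphere and the torus. Then every ergodic invariant probability measure has discrete spectrum.
\end{theorem}

For smooth volume-preserving actions, results of this kind are due to Zimmer \cite{Zim91}, who uses the derivative cocycle.

\begin{remark}
To our knowledge, the earlier cases of Zimmer's conjecture for homeomorphisms are of two kinds. Some concern one-dimensional manifolds, as in Witte \cite{Wit} and Ghys \cite{Ghy}. The others use finite subgroups, as in Bridson--Vogtmann \cite{BV}, and so do not apply to congruence subgroups. The method of \cite{Pol} and \cite{FH06} restricts the dynamics of distorted diffeomorphisms. It does not carry over directly, because linking numbers of a homeomorphism need not be bounded, or even integrable.
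\end{remark}

\begin{remark}
We do not settle the case of $\mathrm{SL}(3,\Z)$, the case of uniform lattices, or the case of actions with no invariant measure. See Section~\ref{sec:final}.
\end{remark}

\noindent
\textit{Convention.} Acting groups are countable, and measures are Borel. In Sections~\ref{sec:strategy}--\ref{sec:key}, $\Sigma$ is closed, connected and oriented, and all actions on surfaces are by orientation-preserving homeomorphisms.

\section{Strategy of the proof of Theorem~\ref{thm:main}}\label{sec:strategy}

Theorem~\ref{thm:spectrum} will show that every ergodic invariant measure for a Chevalley lattice is profinite. To exclude infinite profinite measures, we use the centralizer of a long root element. The following definition records what we need from it.

\begin{definition}\label{def:triple}
A \textit{rigid triple} $(C,N,f)$ consists of a group $C$, a finitely generated nilpotent normal subgroup $N$, and an element $f\in[N,N]$, such that $f$ is central in $C$ and the pair $(C,N)$ has relative property $(\mathrm{T})$.
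\end{definition}

If $N'$ has finite index in $N$, then $[N',N']$ has finite index in $[N,N]$. Hence $[N',N']$ contains a positive power of $f$.

\begin{theorem}\label{thm:key}
Let $(C,N,f)$ be a rigid triple, and let $C$ act on $\Sigma$ preserving a probability measure $\mu$. If the action of $N$ on $(\Sigma,\mu)$ is profinite, then $\mu$-almost every point is periodic for $f$.
\end{theorem}

The topological input to Theorem~\ref{thm:key} is the next proposition, in which no measure appears.

\begin{proposition}\label{prop:plane}
Let a finitely generated nilpotent group $N_1$ act on $\R^2$, and let $h\in[N_1,N_1]$ be central in $N_1$. Let $N_2$ have finite index in $N_1$. Suppose that $N_2$ acts on a connected and simply connected manifold $W$, possibly a point, and that there is a continuous $N_2$-equivariant map
\[
\iota\colon W\to\R^2\setminus\Fix(h).
\]
If $n\geq1$ and $h^n\in N_2$, then $h^n$ has no fixed point in $W$.
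\end{proposition}

To apply it, we show that a profinite measure lifts, after passing to a finite index subgroup, to a finite invariant measure on the universal cover of a component of $\Sigma\setminus\Fix(f^k)$. We do this twice. The first cover is the plane of Proposition~\ref{prop:plane}, and the second is $W$. Brouwer's theorem then supplies the forbidden fixed point in $W$. In effect, these lifts turn a non-integrable linking cocycle into a continuous cocycle over a compact set, where distortion can be used again.

We comment on the origin of the ideas. The cocycle given by the braid of finitely many random points is that of Gambaudo and Ghys \cite{GG}. Lemma~\ref{lem:compact} is due to Chifan and Peterson; see \cite{IT}. The lifting argument in Lemma~\ref{lem:lift} adapts Ioana's cocycle superrigidity for profinite actions \cite{Ioa}. Playing distortion against rotation goes back to \cite{Pol} and \cite{FH06}. Proposition~\ref{prop:plane} rests on Le Calvez's solution \cite{LeC} of the linking problem of Franks.

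\section{Property $(\mathrm{T})$ and braids of random points}\label{sec:braids}

We use the Furstenberg--Zimmer structure theory in the following form; see \cite{Zim76} and \cite[Chapter~3]{KL}. Let $X\to Y$ be an extension of ergodic probability measure preserving $\Gamma$-actions. Then one of the following holds.
\begin{itemize}
\item The extension is \textit{relatively weakly mixing}, in which case every relatively independent joining $X\times_Y\dots\times_YX$ is ergodic.
\item The representation $L^2(X)\ominus L^2(Y)$ contains the representation on $L^2(Y,\mathbb{C}^d)$ defined by some cocycle $u\colon\Gamma\times Y\to\mathrm{U}(d)$, $d\geq1$.
\end{itemize}

\begin{lemma}\label{lem:compact}
Let $\Gamma$ have property $(\mathrm{T})$ and act ergodically on $X$. Let $Y$ be the maximal factor with discrete spectrum. Then $X\to Y$ is relatively weakly mixing.
\end{lemma}

\begin{proof}
By maximality of $Y$, it suffices to show that the representation $\pi$ on $L^2(Y,\mathbb{C}^d)$ defined by a unitary cocycle $u$ is a sum of finite dimensional ones. Realize $Y$ as a homogeneous space of a compact group, with an invariant metric. Let $\nu_\epsilon$ be the normalized restriction of the product measure to the pairs at distance less than $\epsilon$. The group $\Gamma$ acts unitarily on $L^2(\nu_\epsilon;\mathrm{M}_d(\mathbb{C}))$ by
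\[
(\gamma T)(\gamma y,\gamma y')=u(\gamma,y)\,T(y,y')\,u(\gamma,y')^{-1}.
\]
As $\epsilon\to0$, the constant function $I$ is almost invariant. So it is at distance $o(1)$ from an invariant vector $T_\epsilon$. Let $(A_\epsilon\xi)(y)$ be the average of $T_\epsilon(y,y')\xi(y')$ over the $\epsilon$-ball around $y$. Then $A_\epsilon$ is Hilbert--Schmidt and commutes with $\pi$, and $A_\epsilon\xi\to\xi$ for bounded $\xi$. Hence the finite dimensional eigenspaces of the operators $A_\epsilon A_\epsilon^*$ span a dense subspace.
\end{proof}

A group is \textit{poly-free} if it has a finite subnormal series with free quotients. The fundamental group of a closed oriented surface is poly-free.

\begin{lemma}\label{lem:polyfree}
Let $\Gamma$ have property $(\mathrm{T})$ and act ergodically on a probability space $B$, preserving the measure. Let $\Lambda$ be a countable group with a poly-free normal subgroup $\Lambda_0$ of finite index. Then every cocycle $c\colon\Gamma\times B\to\Lambda$ is cohomologous to one with values in a finite subgroup.
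\end{lemma}

\begin{proof}
By Adams and Spatzier \cite{AS}, a cocycle of $\Gamma$ into the automorphism group of a tree has an invariant measurable choice of a vertex or an edge. Hence cocycles into free groups are coboundaries. By induction, so are cocycles into poly-free groups.

Over the finite extension $B\times_c\Lambda/\Lambda_0$, the cocycle $c$ is cohomologous into $\Lambda_0$, and so is a coboundary. This gives a $c$-equivariant map from $B$ to the non-empty finite subsets of $\Lambda$. By ergodicity, its values lie in one $\Lambda$-orbit. The stabilizer of a point of this orbit is the required finite subgroup.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:spectrum}$]
Let $X=(\Sigma,\mu)$ be ergodic, let $Y$ be as in Lemma~\ref{lem:compact}, and suppose that $X\neq Y$. Let $\mu_k$ be the $k$-fold relatively independent joining over $Y$. It is an ergodic measure on $\Sigma^k$, invariant under the symmetric group $\mathfrak{S}_k$. The diagonal is $\mu_2$-null, because it is invariant and $X\neq Y$. So $\mu_k$ lives on tuples of distinct points. Let $B$ be the space of $k$-element subsets of $\Sigma$, with the image measure.

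Take $k\geq3$ and fix $P\in B$. For $Q\in B$, choose in a Borel way a homeomorphism $h_Q$, isotopic to the identity, with $h_Q(P)=Q$. Then
\[
c(\gamma,Q)=[\,h_{\gamma Q}^{-1}\circ\gamma\circ h_Q\,]\in\MCG(\Sigma,P)
\]
is a cocycle. Its values lie in the preimage $\Lambda$ of a finite subgroup of $\MCG(\Sigma)$. The classes that fix $P$ pointwise and are trivial in $\MCG(\Sigma)$ form a normal subgroup of finite index in $\Lambda$. This subgroup is poly-free by the Birman exact sequences \cite[Chapter~4]{FaMa}. By Lemma~\ref{lem:polyfree}, $c$ is cohomologous into a finite subgroup $F$ of $\MCG(\Sigma,P)$.

The action on $(\Sigma^k,\mu_k)$ is the skew product of $B$ with $\mathfrak{S}_k$, defined by $c$ and the map $\MCG(\Sigma,P)\to\mathfrak{S}_k$. Since it is ergodic, $F$ surjects onto $\mathfrak{S}_k$. On the other hand, $F$ is realized by isometries of a finite area hyperbolic metric on $\Sigma\setminus P$ \cite{Ker}. The Hurwitz bound gives
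\[
k!\leq|F|\leq42\,\bigl(k-\chi(\Sigma)\bigr),
\]
which is false for large $k$.
\end{proof}

\section{Key theorem: almost every point is periodic}\label{sec:key}

We need two theorems on an orientation-preserving homeomorphism $h$ of $\R^2$.
\begin{itemize}
\item (Brouwer; see \cite{Fra}.) If $h$ has no fixed point, then every point is wandering. In particular, if $h$ preserves a probability measure, then it has a fixed point.
\item (Le Calvez \cite{LeC}.) If $y$ is a periodic point of period $q\geq2$, then there is a fixed point $z$ such that the rotation number of $y$ in the annulus $\R^2\setminus\{z\}$ is a non-zero element of $\R/\Z$.
\end{itemize}

\begin{proof}[Proof of Proposition~$\ref{prop:plane}$]
Suppose that $h^no=o$ for some $o\in W$. Then $y=\iota(o)$ is periodic for $h$, and its period $q$ is at least $2$. Put $K=\Fix(h)$. This closed set is $N_1$-invariant, since $h$ is central.

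Identify $\R^2$ with $\mathbb{C}$. The space of pairs of distinct points has universal cover
\[
\mathcal{E}=\bigl\{(x,z,\theta): x\neq z,\ e^{2\pi i\theta}=(x-z)/|x-z|\bigr\},
\]
with deck transformation $T\colon\theta\mapsto\theta+1$. Let $\widehat N_1$ be the group of pairs $\hat g$ consisting of an element $g\in N_1$ and a lift to $\mathcal{E}$ of its diagonal action. Since orientation is preserved, $\widehat N_1$ is a central extension of $N_1$ by $\langle T\rangle$. So it is finitely generated and nilpotent. Define a continuous function $w$ by
\[
\hat g(x,z,\theta)=\bigl(gx,\,gz,\,\theta+w(\hat g;x,z)\bigr).
\]
Choose a lift $\hat h$ of $h$ in $[\widehat N_1,\widehat N_1]$. For $z\in K$, put
\[
\rho(z)=\frac1q\,w(\hat h^q;y,z)=\frac1q\sum_{j=0}^{q-1}w(\hat h;h^jy,z)\in\frac1q\Z.
\]
Modulo $1$, this is the rotation number of $y$ around $z$. By Le Calvez's theorem, the set
\[
Z=\{z\in K:\rho(z)\notin\Z\}
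\]
is non-empty. We derive a contradiction in three steps.

\medskip\noindent
\underline{Step 1: $Z$ is compact.} It is closed because $\rho$ is locally constant on $K$. Let $J$ be a compact connected set containing the orbit of $y$. Suppose that $z\in K$ is so far away that $J\cup hJ$ is seen from $z$ within an angle of less than $1/(4q)$ of a full turn. Since $hz=z$, the function $w(\hat h;\cdot,z)$ on $J$ stays within $1/(4q)$ of $\Z$. By connectedness, it stays that close to a single integer. Then so does $\rho(z)\in\frac1q\Z$, and $\rho(z)$ is an integer. Thus $Z$ is bounded.

\medskip\noindent
\underline{Step 2: a continuous cocycle over $K$.} Let $\widehat N_2$ be the preimage of $N_2$ in $\widehat N_1$. For $z\in K$, let $\mathcal{A}_z$ be the set of continuous functions $\Theta\colon W\to\R$ such that $(\iota(u),z,\Theta(u))\in\mathcal{E}$ for all $u$. The space $W$ is simply connected and $\iota(W)$ avoids $z$. Hence $\mathcal{A}_z$ is non-empty, and its elements differ by integers. Each $\hat g\in\widehat N_2$ maps $\mathcal{A}_z$ to $\mathcal{A}_{gz}$ by the rule
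\[
(\hat g\Theta)(gu)=\Theta(u)+w(\hat g;\iota(u),z),
\]
and this defines an action. Therefore
\[
\beta(\hat g,z)=(\hat g\Theta)(o)-\Theta(o),\qquad\Theta\in\mathcal{A}_z,
\]
is a well-defined real cocycle for the action of $\widehat N_2$ on $K$. Explicitly, $\beta(\hat g,z)$ is $w(\hat g;y,z)$ minus the variation of $\frac1{2\pi}\arg(\iota(\cdot)-gz)$ along a path from $o$ to $go$. So $\beta(\hat g,\cdot)$ is continuous. Since $h^no=o$, we have
\begin{equation}\label{eq:beta}
\beta(\hat h^{nk},z)=nk\,\rho(z)\quad(k\geq1),\qquad\beta(T,z)=1.
\end{equation}

\medskip\noindent
\underline{Step 3: distortion.} Let $\hat g\in\widehat N_2$. Since $h$ is central, $\hat g\hat h\hat g^{-1}=\hat hT^m$ for some $m\in\Z$. For $z\in K$, the cocycle identity gives
\[
n\rho(z)=\beta(\hat h^n,z)=\beta(\hat g\hat h^n\hat g^{-1},gz)=n\rho(gz)+nm.
\]
Thus $\rho$ modulo $1$ is $N_2$-invariant, and so is $Z$. As $Z$ is compact, there is a constant $D$ with $|\beta(\hat g,z)|\leq D|\hat g|$ for all $z\in Z$, where $|\cdot|$ is a word length on $\widehat N_2$.

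The element $\hat h$ lies in the commutator subgroup of the nilpotent group $\widehat N_1$, in which $\widehat N_2$ has finite index. Hence $|\hat h^{nk}|=o(k)$. By \eqref{eq:beta}, $\rho$ vanishes on $Z$. This contradicts the definition of $Z$.
\end{proof}

We now construct the spaces to which the proposition will be applied.

\begin{definition}\label{def:lift}
Let a group $N$ act on $\Sigma$, preserving a probability measure $m$ and an open set $U$. A \textit{virtual lift} of $m$ over $U$ is a tuple $(N',V,s,\tilde m)$, where
\begin{itemize}
\item $N'$ has finite index in $N$, and $V$ is an $N'$-invariant component of $U$;
\item $s$ is an action of $N'$ on the universal cover $\widetilde V$ that lifts the action on $V$;
\item $\tilde m$ is an $s(N')$-invariant probability measure on $\widetilde V$ whose projection is absolutely continuous with respect to $m$.
\end{itemize}
\end{definition}

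\begin{lemma}\label{lem:lift}
Let $C$, $N$ and $\mu$ be as in Theorem~$\ref{thm:key}$, and let $U$ be a $C$-invariant open set with $\mu(U)=1$. Then almost every $N$-ergodic component of $\mu$ has a virtual lift over $U$.
\end{lemma}

\begin{proof}
Let $V$ be a component of $U$ of positive measure. Its stabilizer has finite index in $C$, and relative property $(\mathrm{T})$ passes to finite index subgroups. Ergodic components for a finite index subgroup of $N$ are absolutely continuous with respect to those for $N$. So we may replace $C$ and $N$ by the stabilizers of $V$, and $\mu$ by its normalized restriction to $V$.

Let $\widetilde C$ be the countable group of pairs consisting of an element of $C$ and a lift of it to $\widetilde V$. Choose a Borel section $\sigma\colon V\to\widetilde V$. Let $c(g,x)\in\widetilde C$ be the lift of $g$ that takes $\sigma(x)$ to $\sigma(gx)$. Then $c$ is a cocycle.

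Let $N_j$ be the intersection of all subgroups of $N$ of index at most $j$. It has finite index in $N$ and is normal in $C$. Let $m_{j,p}$ be the $N_j$-ergodic component of a point $p$, and put
\[
\nu_j=\int m_{j,p}\otimes m_{j,p}\,d\mu(p).
\]
This is a $C$-invariant measure on $V\times V$. By profiniteness, the $\sigma$-algebras of $N_j$-invariant sets increase to the whole measure algebra. By martingale convergence, $\nu_j\{\phi(x)\neq\phi(y)\}\to0$ for every measurable $\phi$ with countably many values.

Let $C$ act on $V\times V\times\widetilde C$ by
\[
g(x,y,\lambda)=\bigl(gx,\,gy,\,c(g,x)\lambda c(g,y)^{-1}\bigr).
\]
It preserves the product of $\nu_j$ with the counting measure. Let $\xi$ be the indicator function of $\{\lambda=1\}$. In the corresponding $L^2$-space,
\[
\|g\xi-\xi\|^2=2\,\nu_j\{c(g,x)\neq c(g,y)\}\longrightarrow0\qquad(g\in C).
\]
Since $N$ is normal and $(C,N)$ has relative property $(\mathrm{T})$, there are $N$-invariant vectors $\eta_j$ with $\|\eta_j-\xi\|\to0$.

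Disintegrate this norm over $p$. For almost every $p$, there is $j$ such that $\|\eta_j-\xi\|<1/10$ with respect to $m'\otimes m'$, where $m'=m_{j,p}$. Since $N_j$ preserves $m'$ and $\eta_j$, it follows that
\[
(m'\otimes m')\{c(g,x)\neq c(g,y)\}<1/50\qquad\text{for \textit{all} }g\in N_j.
\]
So $c(g,\cdot)$ takes one value $s(g)$ on a set of $m'$-measure greater than $49/50$. The cocycle identity shows that $s\colon N_j\to\widetilde C$ is a homomorphism.

Let $\hat m$ be the $\sigma$-finite lift of $m'$ to $\widetilde V$. The indicator function of $\sigma(V)$ is a unit vector in $L^2(\hat m)$, and every $s(g)$ moves it by less than $1/5$. The vector $\zeta$ of least norm in the closed convex hull of its orbit is therefore non-zero and invariant. Take for $\tilde m$ the normalization of $|\zeta|^2\hat m$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:key}$]
Suppose that the non-periodic points of $f$ have positive measure. They form a $C$-invariant set, so we may assume that they have full measure. The open sets $U_k=\Sigma\setminus\Fix(f^k)$, $k\geq1$, are then $C$-invariant and conull. An orientation-preserving homeomorphism of the sphere has a fixed point, so no component of $U_k$ is a sphere. Hence the universal cover of each component is a plane. By Lemma~\ref{lem:lift}, there is an $N$-ergodic probability measure $m$ that has a virtual lift over every $U_k$.

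Let $(N_1,V_1,s_1,\tilde m_1)$ be a virtual lift of $m$ over $U_1$. Choose $k\geq1$ such that $h=f^k$ lies in $[N_1,N_1]$. Let $(N_2,V_2,s_2,\tilde m_2)$ be a virtual lift of $m$ over $U_k$. Since $m$ is ergodic, we may translate the second lift by an element of $N$ so that the projections of $\tilde m_1$ and $\tilde m_2$ are not mutually singular. Then $V_2\subseteq V_1$, because $U_k\subseteq U_1$. We may also assume that $N_2\leq N_1$.

We make the two lifts compatible. Let $\mathcal{I}$ be the set of lifts $\iota\colon\widetilde V_2\to\widetilde V_1$ of the inclusion. The deck group of $\widetilde V_1$ acts simply transitively on $\mathcal{I}$, and $N_2$ acts on $\mathcal{I}$ by
\[
g\cdot\iota=s_1(g)\circ\iota\circ s_2(g)^{-1}.
\]
Let $\omega(\iota)$ be the total mass of the infimum of the measures $\iota_*\tilde m_2$ and $\tilde m_1$. The function $\omega$ is $N_2$-invariant. It is not identically zero, since the projections are not mutually singular. It tends to zero at infinity on $\mathcal{I}$, since the deck group acts properly and each measure has almost all of its mass on a compact set. Hence some $\iota\in\mathcal{I}$ has a finite orbit. After shrinking $N_2$, this $\iota$ is $N_2$-equivariant.

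The image of $\iota$ projects into $U_k$, so it avoids the fixed points of $s_1(h)$. Choose $n\geq1$ with $h^n\in N_2$. The homeomorphism $s_2(h^n)$ of the plane $\widetilde V_2$ preserves $\tilde m_2$, so it has a fixed point by Brouwer's theorem. This contradicts Proposition~\ref{prop:plane}, applied to the action $s_1$ on $\widetilde V_1\cong\R^2$ and to $W=\widetilde V_2$.
\end{proof}

\section{Chevalley groups, and the proof of the main theorem}\label{sec:proof}

Let $\Phi$ be reduced and irreducible of rank at least $2$, and let $\Gamma$ have finite index in $\E(\Phi,\Z)$. Then $\Gamma$ is a lattice in a connected simple Lie group with finite center and real rank at least $2$. We use the following properties of such a lattice.
\begin{enumerate}[$(a)$]
\item It has property $(\mathrm{T})$, and every infinite normal subgroup has finite index \cite{Mar}.
\item Its image under any homomorphism into $\MCG(\Sigma)$ is finite \cite{FM}, \cite{KM}.
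\item In an ergodic probability measure preserving action, either the measure is carried by a finite orbit, or almost every stabilizer is finite (Stuck--Zimmer \cite{SZ}).
\end{enumerate}

Let $\alpha_0$ be the highest root. Let $\mathbf{N}$ be the algebraic subgroup generated by the root groups $\mathbf{U}_\alpha$ with $(\alpha,\alpha_0)>0$, and let $\mathbf{L}$ be generated by those with $(\alpha,\alpha_0)=0$. Then $\mathbf{N}$ is a Heisenberg group with center $\mathbf{U}_{\alpha_0}$. The semisimple group $\mathbf{L}$ normalizes $\mathbf{N}$ and centralizes $\mathbf{U}_{\alpha_0}$. Put
\[
N=\Gamma\cap\mathbf{N}(\Z),\qquad C=\Gamma\cap\bigl(\mathbf{L}(\Z)\ltimes\mathbf{N}(\Z)\bigr),
\]
and let $f$ generate the infinite cyclic group $[N,N]$. For $\mathrm{Sp}(4,\Z)$, for example, $C$ is commensurable with $\mathrm{SL}(2,\Z)\ltimes H_3(\Z)$, where $H_3$ is the three-dimensional Heisenberg group.

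\begin{lemma}\label{lem:triple}
If $\Phi\neq A_2$, then $(C,N,f)$ is a rigid triple.
\end{lemma}

\begin{proof}
Only relative property $(\mathrm{T})$ needs proof, and we may assume that $\Gamma=\E(\Phi,\Z)$. We first check that $\mathbf{L}$ has no non-zero fixed vector in $M=\mathbf{N}(\R)/\mathbf{U}_{\alpha_0}(\R)$. Outside type $A$, the roots of $\mathbf{L}$ span $\alpha_0^\perp$, so no weight of $M$ is orthogonal to all of them. In type $A_n$ with $n\geq3$, $M$ is the sum of the standard representation of $\mathrm{SL}(n-1)$ and its dual.

By Poincar\'e recurrence, a probability measure on a projective space that is invariant under a unipotent element is carried by its fixed points. Applying this to the root elements, we see that $\mathbf{L}(\Z)$ preserves no probability measure on $\mathbb{P}(M^*)$. By Burger's criterion \cite{Bur}, the pair $(\mathbf{L}(\Z)\ltimes M_\Z,M_\Z)$ has relative property $(\mathrm{T})$, where $M_\Z$ is the image of $N$ in $M$. Up to a finite kernel, $M_\Z$ is the abelianization of $N$. Finally, relative property $(\mathrm{T})$ for the abelianization of a nilpotent normal subgroup implies it for the subgroup itself, by Chatterji, Witte Morris and Shah \cite{CWS}.
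\end{proof}

The next statement also holds in type $A_2$.

\begin{proposition}\label{prop:finite}
Let $\Gamma$ act on a closed connected oriented surface $\Sigma$, preserving orientation. Then:
\begin{enumerate}[$(1)$]
\item every ergodic invariant probability measure is profinite;
\item some finite index subgroup of $\Gamma$ fixes every point whose $\Gamma$-orbit is finite.
\end{enumerate}
\end{proposition}

\begin{proof}
$(1)$ By $(a)$, $(b)$ and Theorem~\ref{thm:spectrum}, the measure has discrete spectrum. In a finite dimensional unitary representation of $\Gamma$, the nilpotent group $N$ has virtually abelian image. So the kernel contains a positive power of $f$, and it has finite index by $(a)$.

$(2)$ We may assume that there is a finite orbit. Let $\Gamma_1$ be a finite index subgroup that fixes a point $p$ and is trivial in $\MCG(\Sigma)$. We construct an action of $\Gamma_1$ on a plane $\Pi$.

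If $\Sigma$ is the sphere, let $\Pi=\Sigma\setminus\{p\}$. Otherwise, let $\Pi$ be the universal cover, and take the lifts that fix a chosen preimage of $p$. In this case, $\pi_1(\Sigma,p)$ is poly-free, so it receives no non-trivial homomorphism from a Kazhdan group. Since $\Gamma_1$ acts on $\pi_1(\Sigma,p)$ by inner automorphisms, it acts trivially. So the lifts commute with the deck group. If $y\in\Sigma$ has finite orbit, then the action of its stabilizer on a preimage of $y$ defines a homomorphism into the deck group, which is again trivial. Thus points with finite orbit lift to points with finite orbit.

Put $N_1=N\cap\Gamma_1$, and choose a positive power $h$ of $f$ in $[N_1,N_1]$. Let $y\in\Pi$ have finite orbit. If $hy\neq y$, then Proposition~\ref{prop:plane} fails for $W=\{y\}$, with $N_2$ the stabilizer of $y$ in $N_1$. Hence $h$ fixes every point of $\Sigma$ with finite orbit. The pointwise stabilizer of the set of these points is therefore an infinite normal subgroup of $\Gamma$. It has finite index by $(a)$.
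\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thm:main}$]
$(i)$ The action extends to the double of $\Sigma$ along its boundary, and lifts canonically to the orientation cover. Invariant measures extend and lift accordingly. After passing to a subgroup of index at most $2$, we may therefore assume that $\Sigma$ is closed and oriented, and that orientation is preserved.

Let $\mu$ be an ergodic $\Gamma$-invariant probability measure. It is profinite by Proposition~\ref{prop:finite}$(1)$. By Lemma~\ref{lem:triple} and Theorem~\ref{thm:key}, almost every point is fixed by a positive power of $f$. So almost every stabilizer is infinite, and $\mu$ is carried by a finite orbit by $(c)$.

Let $\Gamma_0$ be the subgroup given by Proposition~\ref{prop:finite}$(2)$. By ergodic decomposition, the closed set $\Fix(\Gamma_0)$ has full measure for every $\Gamma$-invariant probability measure. Hence it contains every support.

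\medskip
$(ii)$ Write $E=\E(\Phi,A)$, and let $\phi\colon\Gamma\to\Homeo(\Sigma,\mu)$ be a homomorphism. We may assume that $\Gamma$ is normal in $E$. Let $\phi_1,\dots,\phi_t$ be the compositions of $\phi$ with conjugation by representatives of $E/\Gamma$. Then $\mathcal{K}=\bigcap_i\ker\phi_i$ is normal in $E$. We show that $E/\mathcal{K}$ is finite.

Apply $(i)$ to the preimage of $\Gamma$ in $\E(\Phi,\Z)$. Since $\mu$ has full support, there is $l\geq1$ with $x_\alpha(l)\in\mathcal{K}$ for all $\alpha$. We claim that
\begin{equation}\label{eq:exponent}
x_\alpha(2l^2a)\in\mathcal{K}\qquad(\alpha\in\Phi,\ a\in A).
\end{equation}
By conjugation, it suffices to check one root of each length. We compute modulo $\mathcal{K}$. In a subsystem of type $A_2$, the claim follows from
\[
1=[x_\gamma(a),x_\delta(l)]=x_{\gamma+\delta}(\pm la).
\]
In type $B_2$ or $G_2$, let $\gamma$ be the long and $\delta$ the short simple root. In $G_2$ the long roots form a system $A_2$, so their root groups are already trivial on $lA$. In both types, the relations $[x_\gamma(a),x_\delta(\pm l)]=1$ thus become
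\[
x_{\gamma+\delta}(la)\,x_{\gamma+2\delta}(\varepsilon l^2a)=1=x_{\gamma+\delta}(-la)\,x_{\gamma+2\delta}(\varepsilon l^2a)
\]
for a sign $\varepsilon$. Hence $x_{\gamma+\delta}(2la)=1$ and $x_{\gamma+2\delta}(2l^2a)=1$, which proves \eqref{eq:exponent}.

So each $\phi_i(\Gamma\cap x_\alpha(A))$ is an abelian group of finite exponent. By Mann and Su \cite{MS}, for each prime $p$ the rank of an elementary abelian $p$-group acting faithfully on a given compact manifold is bounded. These groups are therefore finite, and every root group has finite image in $E/\mathcal{K}$.

Now we use the bounded generation lemma \cite[Lemma~4.2]{Mim}, which rests on work of Stepanov \cite{Ste}. It provides a number $D$ such that every $E$-conjugate of a root unipotent is a product of at most $D$ root unipotents. Consequently, $E/\mathcal{K}$ is generated by a finite conjugation-invariant set of torsion elements. By Dicman's lemma \cite[14.5.7]{Rob}, such a group is finite.
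\end{proof}

\section{Final remarks on other lattices}\label{sec:final}

The main theorem extends to most arithmetic groups of higher rational rank.

\begin{proposition}
Let $\mathbf{G}$ be a connected almost $\mathbb{Q}$-simple group of $\mathbb{Q}$-rank at least $2$, whose relative root system is not $A_2$. Then Theorem~$\ref{thm:main}(i)$ holds for every arithmetic subgroup $\Lambda$ of $\mathbf{G}(\mathbb{Q})$.
\end{proposition}

\begin{proof}
By Borel and Tits \cite[7.2]{BT}, $\mathbf{G}$ contains a $\mathbb{Q}$-split subgroup whose root system $\Phi$ consists of the non-multipliable relative roots. This system is irreducible, has rank at least $2$, and is not $A_2$. So a finite index subgroup of $\E(\Phi,\Z)$ maps to $\Lambda$ with finite kernel. By Theorem~\ref{thm:main}$(i)$, the pointwise stabilizer in $\Lambda$ of the union of the supports of the $\Lambda$-invariant measures is infinite. It is normal, so it has finite index by the normal subgroup theorem \cite{Mar}.
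\end{proof}

For finite index subgroups of $\mathrm{SL}(3,\Z)$, Proposition~\ref{prop:finite} leaves one case open, that of an infinite profinite ergodic measure. Our argument does not reach it, because the centralizer of a root element is virtually nilpotent and Lemma~\ref{lem:lift} does not apply. Uniform lattices have no unipotent elements. For those with property $(\mathrm{T})$, we obtain only the conclusion of Theorem~\ref{thm:spectrum}.

\end{document}
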